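\documentclass[reqno]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Start}{\mathsf{start}}
\newcommand{\Stop}{\mathsf{stop}}
\newcommand{\Acc}{\mathsf{accept}}
\newcommand{\Cnt}{\mathsf{count}}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\Mid}{\mathrm{mid}}

\begin{document}
\title{Strong dynamical localization is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

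\begin{abstract}
We prove that no algorithm can tell whether a nearest-neighbor operator on $\ZZ^2$ with an i.i.d.\ matrix potential is exponentially localized or has purely absolutely continuous spectrum and ballistic transport, even when a Wegner estimate is known. The construction also yields a fixed one-parameter family with an uncomputable phase diagram, and shows that without a Wegner estimate no finite-volume criterion characterizes strong dynamical localization.
\end{abstract}

\maketitle

\section{Introduction}

We show in this paper that Anderson localization is algorithmically undecidable, already for nearest-neighbor operators in $\ell^2(\ZZ^2;\CC^N)$ with an i.i.d.\ potential. This sets a limit to a program that began with \cite{anderson}: to read off from the law of the disorder whether waves propagate. A principal tool of that program is multi-scale analysis \cite{fs,vdk}. Its input is a Wegner estimate and a resolvent bound in one sufficiently large box. Building on \cite{gdb}, Damanik and Stollmann \cite{ds} showed that its output includes strong dynamical localization,
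\begin{equation}\label{sdl}
\EE\Big\{\sup_t\big\||X|^pe^{-itH(\omega)}P_I(H(\omega))\chi_0\big\|\Big\}<\infty ,
\end{equation}
where $P_I$ is the spectral projection onto an interval $I$ and $\chi_0$ localizes at the origin. Germinet and Klein obtained all $p$ at once \cite{gk1}. For Schr\"odinger operators with a Wegner estimate they also proved the converse \cite{gk2}, so that localization, when it occurs, is visible in a finite box. See \cite{asfh} for the corresponding fractional moment criteria.

Three questions suggest themselves. Is delocalization also visible in a finite box? Can one say in advance how large the box must be? Can the Wegner estimate be dropped? Special cases give some hope. On strips there is an algebraic criterion for simplicity of the Lyapunov spectrum \cite{gm}, and scalar potentials on $\ZZ$ given by block factors are well understood \cite{dgk}. Bernoulli potentials can be treated without an a priori Wegner estimate \cite{bk,llz}. Recent preprints announce pure point spectrum for the scalar Anderson model on $\ZZ^2$, and absolutely continuous spectrum at weak disorder in higher dimensions \cite{oai}.

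For general finite-range i.i.d.\ operators the answer to all three questions is no. From a Turing machine $M$ we compute an operator $H^M$ whose density of states is the arcsine law, whatever $M$ is. If $M$ runs forever, $H^M$ has purely absolutely continuous spectrum and ballistic transport. If $M$ halts, then
$$
\EE\Big\{\sup_{|\eta|\le1}\|\chi_x\eta(H^M(\omega))\chi_y\|\Big\}\le Ce^{-c|x-y|}.
$$
A second construction reverses the roles: it satisfies \eqref{sdl} for all $p$ exactly if $M$ runs forever. Thus neither the localized nor the delocalized models can be listed by an algorithm. We also find one analytic family, with fixed $N$, for which the set of localized parameters is not computable.

Undecidability is known for the spectral gap and for phase diagrams of interacting spin systems \cite{cpw,bcw}, where the computation is stored in a many-body state. Colbrook \cite{c} and Colbrook and Coote \cite{cc} prove that spectral types of Schr\"odinger operators cannot be computed. There the potential is an infinite object, accessed through its values or through a program. We have one particle and finitely many coefficients, and the computation has to be found in the noise. Closest to this is the work of Grabowski \cite{g1,g2}, who lets read-only machines run on Bernoulli shifts and shows that the vanishing of certain $\ell^2$-kernels is undecidable. His operators split into finite blocks. In order to reach spectral type and transport, we must make every failed computation exactly reflectionless at all energies, and we must leave no bound states behind.

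Several ingredients are borrowed. Automata walking on pictures go back to \cite{bh}. We make them reversible by walking around the tree of computations, as in \cite{sipser,lmt}. The one-dimensional estimates are variants of the Kunz--Souillard method \cite{ks}; for localization of random quantum walks see \cite{jm}. The critical chains in Section 4 are of the kind studied by Dyson and Sinai \cite{dyson,sinai}, see also \cite{msb}, and the exchange of two drifts in Section 4.3 is modeled on an example of Kifer \cite{kifer}. We include proofs of the one-dimensional facts we use.

Our operators are matrix-valued, their hopping matrices are not invertible, and they are finely tuned. We make no claim of undecidability for the scalar Anderson model. The results carry over to $\ZZ^d$, $d\ge3$, by stacking independent layers.

Section 2 describes the models and the basic construction. Section 3 contains the main theorem. In Section 4 we turn to phase diagrams and to multi-scale analysis without a Wegner estimate.

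\section{The computational scenario}

We write $|x|$ for the maximum norm, $\Lambda_n(x)=\{y\in\ZZ^2;\,|y-x|\le n\}$, and $\chi_x$ for the projection onto the site $x$. Positive constants $c,C$ may depend on the model and may change from line to line.

\begin{definition}
A {\em finite model} is a self-adjoint operator $H(\omega)=T+V_\omega$ in $\ell^2(\ZZ^2;\CC^N)$ of the following form. The operator $T$ is non-random and translation invariant, couples only equal or adjacent sites, and has algebraic entries. The potential is $V_\omega(x)=V(a_x,\xi_x,\xi_x')$. Here $a_x$ is uniform on a finite set, $\xi_x$ and $\xi'_x$ are uniform on $[0,1]$, and all these variables are independent. The entries of $V(a,\xi,\xi')$ are polynomials in $\xi,\xi',e^{\pm2\pi i\xi},e^{\pm2\pi i\xi'}$ with algebraic coefficients.
\end{definition}

A finite model is thus specified by a finite string. We say that it satisfies {\bf (SDL)} on $I$ if \eqref{sdl} holds for every $p>0$. Put
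$$
Q(x,y)=\sup\{\|\chi_x\eta(H(\omega))\chi_y\|;\ \eta\mbox{ Borel},\ |\eta|\le1\}.
$$
If $\EE\{Q(x,y)\}$ decays faster than every power of $|x-y|$, then (SDL) holds on $\RR$, and the spectrum is almost surely pure point by the RAGE theorem. The supremum may be restricted to continuous $\eta$. Hence $Q$ is lower semicontinuous under strong convergence, and by Fatou's lemma it can be estimated through finite truncations. The same applies to unitary operators, and to functions $\eta$ supported in a given open set.

Our Turing machines have one tape with cells $1,2,\dots$, which the head never leaves. The head starts in the state $q_0$ on the blank cell $1$, and the input $j\ge0$ is a block of $j$ ones in the next cells. The halting state differs from $q_0$. A configuration of a machine $M$ is a word whose letters are tape symbols, or pairs of a state and a tape symbol. Let $\mathcal A$ consist of these letters and four markers $\circ,\vdash,\dashv,\dagger$, and write $\square$ for the blank.

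Let $\Phi(a,b,c)$ be the content, after one step of $M$, of a cell that contains $b$ and has neighbors $a,c$. Neighbors $\circ,\vdash,\dashv$ count as blanks, and $\Phi(a,\dashv,c)={\dashv}$ for all $a,c$. Thus a head that moves onto $\dashv$ disappears. For the remaining, meaningless triples $\Phi$ is undefined. Note that $\Phi$ never takes the values $\circ,\vdash,\dagger$.

Let $a_x$, $x\in\ZZ^2$, be independent and uniform on $\mathcal A$. The {\em reader} is a finite automaton that walks on this picture without writing. It checks whether a halting computation of $M$ is drawn there, row above row. Its rules are as follows.

\begin{itemize}
\item[(R1)] If the starting site does not carry $\circ$, stop. Otherwise walk east, expecting a word $\circ\,(q_0,\square)\,1\cdots1\,\square\cdots\square\dashv$.
\item[(R2)] After stepping on $\dashv$, walk west to the nearest $\circ$ or $\vdash$. Step north, expecting $\vdash$. Then walk east, expecting each letter to be $\Phi$ of the three letters below it. After stepping on $\dashv$, repeat (R2).
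\item[(R3)] An expected letter is inspected before it is stepped on. If it is not there, stay and adopt the verdict ``no''. After stepping on a letter that contains the halting state, adopt the verdict ``yes''. With a verdict, walk west to the nearest $\circ$ or $\vdash$, then south to the nearest $\circ$, and stop.
\item[(R4)] When standing on $\dagger$, stop, regardless of the other rules.
\end{itemize}

Each move depends on finitely many nearby letters. We replace it by a fixed finite itinerary that collects these letters one at a time. The reader then has the following normal form, which can be computed from $M$. There are a finite set $S$ of states, displacements $e(s)\in\{0,\pm e_1,\pm e_2\}$, and a transition function $\delta$, and a move is
\begin{equation}\label{move}
(x,s)\longmapsto(x+e(s'),s'),\qquad s'=\delta(s,a_x).
\end{equation}
Four states are distinguished, each with displacement $0$. The state $\Start$ is never entered. The state $\Stop$ is the only one without a move. The state $\Acc$ is passed once when the verdict ``yes'' is adopted, and $\Cnt$ is passed once for each westward step made with that verdict.

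Iterating \eqref{move} gives a {\em run}. We have to consider runs that begin in arbitrary states. The site $x$ is {\em accepting} if the run from $(x,\Start)$ passes $\Acc$, and $n_x$ denotes the number of its visits to $\Cnt$.

\begin{lemma}\label{l22}
The reader has the following properties.
\smallskip

\noindent{\bf (TAIL)} For every $(x,s)$, the probability that the run from $(x,s)$ is infinite or leaves $\Lambda_n(x)$ is at most $Ce^{-cn}$.
\smallskip

\noindent{\bf (RET)} Almost surely, the run from $(x,\Start)$ ends in $(x,\Stop)$.
\smallskip

\noindent{\bf (HALT)} If $x$ is accepting, then $M$ halts on some input with its head on cell $n_x$. Conversely, suppose that $M$ halts on some input with its head on cell $n$. Then, with probability at least $1-Ce^{-cr}$, a given horizontal segment of $r$ sites contains at least $cr$ accepting sites with $n_x=n$.
\smallskip

\noindent{\bf (REN)} Suppose that $M$ halts on some input, and condition on $0$ being accepting. Let $(x_i)_{i\in\ZZ}$ be the accepting sites in its row, in order, with $x_0=0$, and let $G_i=|x_{i+1}-x_i|$. Then the pairs $(n_{x_i},G_i)$ are i.i.d., and $G_0$ is non-constant with an exponential tail.
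\end{lemma}

\begin{proof}[{\bf Proof.}]
A run that begins inside an itinerary finishes it in boundedly many moves. After that it makes at most one eastward and one westward walk. It then climbs a column of letters $\vdash$, making an eastward and a westward walk in each row, and ends with at most one southward walk. It does stay with one column, because an eastward walk never steps on $\circ$ or $\vdash$. No walk passes a $\dagger$. So if every horizontal or vertical segment of $n$ sites in $\Lambda_{4n}(x)$ contains a $\dagger$, the run stops and stays within distance $2n+C$ of $x$. This condition fails with probability at most $Cn^2e^{-cn}$, which gives (TAIL).

A run from $(x,\Start)$ with $a_x=\circ$ only walks over letters it has verified. Its westward walks therefore end in the column of $x$, and its southward walk ends at $x$. This is (RET).

The verified rows are consecutive configurations of $M$ for as long as they contain a head, and a head that has disappeared does not return. This proves the first part of (HALT). For the second, the diagram of a halting computation is a finite pattern. Its occurrences at disjoint positions are independent and have positive probability, so Chernoff's bound applies.

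Finally, cut the plane into vertical strips just to the left of each $\circ$ in the row of $0$. Given $a_0=\circ$, these strips are i.i.d., with geometrically distributed widths. The verdict and the number $n_x$ at the $\circ$ of a strip are determined by that strip. Grouping the strips from one accepting site to the next gives (REN). The gap $G_0$ is unbounded, since a diagram may be followed by any number of letters $\dagger$.
\end{proof}

We now turn runs into wires. An {\em orbital} is a copy of $\CC^2$ attached to a site. A {\em step} $b\to b'$ is an ordered pair of orbitals together with a real orthogonal $2\times2$ matrix $O_b$. Let $R(\vartheta)$ be the rotation by $\vartheta$. Given angles $\vartheta(s)$, $s\in S$, let $\Theta_x$ be the sum of $\vartheta(s)$ along the run from $(x,\Start)$, both ends included.

\begin{proposition}\label{p23}
There is a system of $4|S|$ orbitals per site, and of steps between them, with the following properties.
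\begin{itemize}
\item[{\rm (i)}] Every step is a {\em hop} or a {\em turn}. Hops are non-random and translation invariant, and join equal or adjacent sites. Turns stay within one site $y$ and depend only on $a_y$.
\item[{\rm (ii)}] Almost surely, the steps partition the orbitals into finite paths $\mathcal W_x$, $x\in\ZZ^2$, called {\em wires}. The first orbital $f_x$ and the last orbital $l_x$ of $\mathcal W_x$ are fixed orbitals at $x$. Hops and turns alternate, beginning and ending with a hop.
\item[{\rm (iii)}] The ordered product of the matrices along $\mathcal W_x$ is $R(\Theta_x)$.
\item[{\rm (iv)}] The probability that some wire meets the site $x$ and leaves $\Lambda_n(x)$ is at most $Ce^{-cn}$.
\end{itemize}
\end{proposition}

\begin{proof}[{\bf Proof.}]
Call $v'\in\ZZ^2\times S$ a child of $v$ if \eqref{move} takes $v'$ to $v$. By (TAIL) and Borel--Cantelli, $\ZZ^2\times S$ is almost surely a disjoint union of finite trees with roots $(x,\Stop)$. By (RET), the tree with root $(x,\Stop)$ contains exactly one vertex in the state $\Start$, namely the leaf $(x,\Start)$.

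To $v=(x,s)$ we assign orbitals $v^1,v^4$ at the site $x$ and orbitals $v^2,v^3$ at the site $y=x-e(s)$. The hops are $v^1\to v^2$ and $v^3\to v^4$. The children $v_1,\dots,v_k$ of $v$, listed according to a fixed order on $S$, all lie at $y$ and are determined by $a_y$. The turns are
$$
v^2\to v_1^1,\qquad v_i^4\to v_{i+1}^1\quad(1\le i<k),\qquad v_k^4\to v^3 ,
$$
or just $v^2\to v^3$ if $k=0$. By induction on the height, the path from $v^1$ to $v^4$ visits each orbital of the subtree of $v$ exactly once. This gives (i) and (ii), with $f_x=(x,\Stop)^1$ and $l_x=(x,\Stop)^4$.

Put $R(\vartheta(s)/2)$ on $v^1\to v^2$ and $R(-\vartheta(s)/2)$ on $v^3\to v^4$. Put $Z=\diag(1,-1)$ on the turn $(x,\Start)^2\to(x,\Start)^3$, and the identity on all other turns. Every subtree without the leaf $(x,\Start)$ contributes the identity. The product along $\mathcal W_x$ is therefore
$$
R(-\Theta_x/2)\,Z\,R(\Theta_x/2)=Z\,R(\Theta_x).
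$$
Multiplying the matrix of the last hop by $Z$ from the left gives (iii).

If a wire meets $x$ and $x'\notin\Lambda_n(x)$, then two runs that begin within distance $1$ of $x$ and of $x'$ end at the same site. Either the first travels at least $n/2-1$, or the second travels at least $|x'-x|/2-1$. Summing (TAIL) over $x'$ gives (iv).
\end{proof}

Each of our models adds a few orbitals at every site $x$. Together with $\mathcal W_x$ they form the {\em cell} of $x$. By (iv), a cell with more than $\ell$ orbitals meets a given site with probability at most $Ce^{-c\sqrt\ell}$.

\section{The halting problem reduces to Anderson localization}

Except in Section 4.2, we let every machine erase its input first. It then halts on all inputs or on none, and no algorithm decides which. By $H_\Lambda^{\rm per}$ we denote the restriction of a finite model to a square $\Lambda$ with periodic boundary conditions. Here is our main result.

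\begin{theorem}\label{t31}
There is an algorithm that assigns to each Turing machine $M$ a finite model $H=H^M$ with the following properties. For all squares $\Lambda$ and Borel sets $J\subset[-2,2]$,
\begin{equation}\label{wegner}
\EE\{\tr P_J(H^{\rm per}_\Lambda)\}=N|\Lambda|\int_J\frac{dE}{\pi\sqrt{4-E^2}} .
\end{equation}
\begin{itemize}
\item[{\rm (a)}] If $M$ does not halt, then almost surely $H$ has purely absolutely continuous spectrum and
$$
\liminf_{t\to\infty}\ t^{-1}\big\||X|e^{-itH}\chi_0\big\|>0 .
$$
\item[{\rm (b)}] If $M$ halts, then $\EE\{Q(x,y)\}\le Ce^{-c|x-y|}$. In particular, {\rm (SDL)} holds on $\RR$, and almost surely $H$ has a complete system of exponentially decaying eigenfunctions.
\end{itemize}
\end{theorem}

By \eqref{wegner}, $H^{\rm per}_\Lambda$ has an eigenvalue within $\epsilon$ of a given energy with probability at most $C|\Lambda|\sqrt\epsilon$. This is more than the Wegner estimate required in \cite{ds}.

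The idea is as follows. Every row of $\ZZ^2$ gets an eastbound and a westbound lane. At the site $x$ the two lanes enter $\mathcal W_x$ together, as the two components of $\CC^2$. They return after the same random delay, mixed by $R(\Theta_x)$. A delay scatters nothing, and the wires use up all orbitals. So without accepting sites the motion is free. An accepting site acts as a half-transparent mirror, and any positive density of such mirrors causes localization by interference.

\begin{proof}[{\bf Proof.}]
{\bf Step 1.} {\it The operator.} Let $\vartheta(\Acc)=\pi/4$ and $\vartheta(s)=0$ otherwise. Thus $\Theta_x=\pi/4$ at accepting sites and $\Theta_x=0$ elsewhere. Put $\alpha_x=2\pi\xi_x$ and $\beta_x=2\pi\xi_x'$.

Add orbitals $\In_x$ and $\Out_x$ at each site. Add a turn $\In_x\to f_x$ with the identity matrix and a turn $l_x\to\Out_x$ with the matrix $\diag(e^{i\beta_x},1)$. Add two scalar hops. One takes the first component of $\Out_x$ to the first component of $\In_{x+e_1}$. The other takes the second component of $\Out_x$ to the second component of $\In_{x-e_1}$. Finally, multiply the matrices of all turns at the site $y$ by $e^{i\alpha_y}$.

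Let $\mathcal H_1$ be spanned by the orbitals $v^1,v^3,\Out_x$, and $\mathcal H_2$ by the orbitals $v^2,v^4,\In_x$. Moving vectors along the hops defines a unitary map $U_{\rm hop}:\mathcal H_1\to\mathcal H_2$. Moving them along the turns defines a map $U_{\rm turn}:\mathcal H_2\to\mathcal H_1$, which is unitary site by site. Hence $U=U_{\rm hop}+U_{\rm turn}$ is unitary, and
$$
H=U+U^*=(U_{\rm hop}+U_{\rm hop}^*)+(U_{\rm turn}+U_{\rm turn}^*)
$$
is a finite model that can be computed from $M$. The cells of the sites in one row span a reducing subspace of $U$.

\smallskip
{\bf Step 2.} {\it The density of states.} The same local rules define a unitary operator $U$ on a torus, and $H_\Lambda^{\rm per}=U+U^*$. Adding $2\tau$ to all $\alpha_y$ preserves the law of $U$. It replaces $U$ by
$$
U_{\rm hop}+e^{2i\tau}U_{\rm turn}=D(e^{i\tau}U)D^{-1},
$$
where $D$ equals $e^{i\tau}$ on $\mathcal H_1$ and $1$ on $\mathcal H_2$. The expected eigenvalue counting measure of $U$ is therefore uniform on the circle. Its image under $z\mapsto z+\bar z$ is \eqref{wegner}.

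\smallskip
{\bf Step 3.} {\it Proof of {\rm (a)}.} By (HALT), all $\Theta_x$ vanish. A power of $U$ thus carries the first component of $\In_x$ through the cell of $x$ to that of $\In_{x+e_1}$, up to a phase. Likewise the second component goes to that of $\In_{x-e_1}$. At every orbital of the cell, the two vectors form an orthonormal basis. Hence $U$ is a direct sum of bilateral shifts, two for each row. So $H$ is a direct sum of copies of the adjacency operator of $\ZZ$, and its spectrum is purely absolutely continuous.

Let $\psi_0$ be the first basis vector of $\In_0$. Then $\psi_k=U^k\psi_0$ sits at a single site $X_k$, and belongs to the cell of some site $m_ke_1$. By the ergodic theorem, $k/m_k$ tends to the expected number of orbitals in a cell, which is finite. By Proposition \ref{p23}(iv) and Borel--Cantelli, $|X_k-m_ke_1|=O(\log|k|)$. Thus $|X_k|\ge c|k|-C(\omega)$. For the free evolution on $\ZZ$ we have $\sum_kk^2|\langle\psi_k,e^{-itH}\psi_0\rangle|^2=2t^2$, and (a) follows.

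\smallskip
{\bf Step 4.} {\it Eigenfunctions in one row.} Fix the letters and the $\alpha_y$, and number the cells of a row by $j\in\ZZ$. Keep the cells with $|j|\le L$. Redirect the first component of $\Out_L$ to the second component of $\In_L$, and the second component of $\Out_{-L}$ to the first component of $\In_{-L}$. The resulting unitary matrices $U_L$ converge strongly to $U$ on this row.

Let $U_L\psi=z\psi$, and let $\psi_j^+,\psi_j^-$ be the two components of $\psi(\Out_j)$. Following the steps through cell $j$, we find
\begin{equation}\label{scatter}
\begin{pmatrix}\psi_j^+\\ \psi_j^-\end{pmatrix}
=\zeta_j(z)\begin{pmatrix}e^{i\beta_j}&0\\0&1\end{pmatrix}
\begin{pmatrix}\cos\Theta_j&-\sin\Theta_j\\ \sin\Theta_j&\cos\Theta_j\end{pmatrix}
\begin{pmatrix}\psi_{j-1}^+\\ \psi_{j+1}^-\end{pmatrix}.
\end{equation}
Here $|\zeta_j(z)|=1$, $\zeta_j$ does not depend on the $\beta$'s, and we have set $\psi^-_{L+1}=\psi_L^+$ and $\psi^+_{-L-1}=\psi^-_{-L}$. Define, downwards from $m_L=1$,
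$$
u_j=\zeta_je^{i\beta_j}m_j,\qquad m_{j-1}=\zeta_j\,\frac{\sin\Theta_j+u_j}{1+u_j\sin\Theta_j}.
$$
Then $|m_j|=1$, and among the $\beta$'s only $\beta_{j+1},\dots,\beta_L$ enter $m_j(z)$. By downward induction, \eqref{scatter} gives $\psi^-_{j+1}=m_j\psi^+_j$ and
$$
|\psi_j^+|=F_j(z)\,|\psi^+_{j-1}|,\qquad F_j(z)=\frac{\cos\Theta_j}{|1+u_j\sin\Theta_j|}\ge\sqrt2-1 .
$$
For every orbital $b$ of cell $j$, it follows that
$$
\|\psi(b)\|^2=|\psi^+_{j-1}|^2+|\psi^+_j|^2\le7|\psi_j^+|^2 .
$$

\smallskip
{\bf Step 5.} {\it Averaging.} Let $b,b'$ be orbitals in the cells $i<j$ of one row, with projections $\chi_b,\chi_{b'}$. Let $\nu(i,j)$ be the number of accepting sites in $(i,j]$.

\smallskip
{\bf Claim.} There is an absolute constant $\kappa<1$ such that the average over the $\beta$'s satisfies
\begin{equation}\label{row}
\EE_\beta\Big\{\sup_{|\eta|\le1}\|\chi_b\,\eta(U)\chi_{b'}\|\Big\}\le7\kappa^{\nu(i,j)} .
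\end{equation}

{\it Proof.} It suffices to treat $U_L$. Let $\mu$ be its spectral measure for the first basis vector of $\Out_i$. Expand in an orthonormal eigenbasis. By Step 4, the supremum is at most
$$
7\sum_\psi|\psi_i^+||\psi_j^+|=7\int F_{i+1}(z)\cdots F_j(z)\,d\mu(z).
$$
The integrand does not depend on $\beta_i$. For $k\ge1$, the moment $\int z^kd\mu$ is a polynomial in $e^{i\beta_i}$ without constant term. So averaging over $\beta_i$ turns $\mu$ into normalized Lebesgue measure. Now fix $z$ and average over $\beta_{i+1},\dots,\beta_j$, in this order. Each variable occurs only in the first remaining factor. A non-accepting site contributes $1$, and an accepting site contributes
$$
\kappa=\int_0^{2\pi}\frac1{|\sqrt2+e^{i\tau}|}\,\frac{d\tau}{2\pi}.
$$
The integrand is not constant and its square has mean $1$. Hence $\kappa<1$.

\smallskip
{\bf Step 6.} {\it Proof of {\rm (b)}.} Let $r=|x-y|$. By Proposition \ref{p23}(iv) and (HALT), the letters have the following two properties with probability at least $1-Ce^{-cr}$. Every orbital at $x$ belongs to the cell of a site in $\Lambda_{r/4}(x)$, and likewise for $y$. Every horizontal segment of $\lfloor r/2\rfloor$ sites in $\Lambda_{2r}(x)$ contains at least $cr$ accepting sites.

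For such letters, sum \eqref{row} over the orbitals $b$ at $x$ and $b'$ at $y$. Pairs whose cells belong to different rows contribute nothing. Since functions of $H$ are functions of $U$, we get $\EE_\beta\{Q(x,y)\}\le C\kappa^{cr}$. For the other letters we use $Q\le1$. This proves the bound in (b).

By Borel--Cantelli, $Q(\cdot,y)$ almost surely decays exponentially for every $y$. Then so do the vectors in the range of $P_{\{E\}}(H)\chi_y$. These span the space, because the spectrum is pure point.
\end{proof}

Let $m(t)=\EE\{\||X|e^{-itH}\chi_0\|_{\rm HS}^2\}$. If $\sup_tm(t)$ is finite, we call its square root the localization length of $H$.

\begin{corollary}\label{c32}
Consider the finite models that satisfy \eqref{wegner}.
\begin{itemize}
\item[{\rm (i)}] Each of the following is undecidable: {\rm (SDL)} on $\RR$, pure point spectrum, the presence of absolutely continuous spectrum, and ballistic transport.
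\item[{\rm (ii)}] No algorithm terminates on exactly those of these models for which {\rm (SDL)} fails.
\item[{\rm (iii)}] The localization length, where finite, is not bounded by any computable function of the model.
\item[{\rm (iv)}] If {\rm ZFC} is consistent, one can write down such a model whose spectrum is almost surely purely absolutely continuous, while {\rm ZFC} does not refute that it is exponentially localized.
\end{itemize}
\end{corollary}

\begin{proof}[{\bf Proof.}]
Parts (i) and (ii) hold because the non-halting machines are not recursively enumerable. For (iii), note that $m(t)$ can be computed to any precision from the exponential series. In case (a) of the theorem, $m(t)\to\infty$ by Fatou's lemma. Given a computable bound, we could run $M$ and simultaneously search for an integer $t$ at which $m(t)$ violates the bound. Exactly one of the two would terminate, and this would decide the halting problem. For (iv), let $M$ search for a contradiction in ZFC and apply G\"odel's second incompleteness theorem.
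\end{proof}

{\it Remark.} If one gives up \eqref{wegner}, the potential may be taken real and two-valued. Enlarge $\mathcal A$ to $2^k$ letters by adding copies of $\dagger$. Put one fair bit on each site, and let the reader treat $k$ consecutive bits as a letter, with horizontal steps of length $k$. Then (TAIL), (RET) and (HALT) persist. Omit the phases and take $\vartheta(\Acc)=\pi/2$. Step 3 is unchanged. Accepting sites now reflect totally, so if $M$ halts, $U$ splits into finite blocks and Step 6 applies. Thus (a) and (b) also hold for matrix-valued Bernoulli--Anderson models.

\section{Applications}

We now use the wires to build non-negative operators, for which the issue is localization at the bottom of the spectrum. They are defined by quadratic forms that contain the term
$$
\mathcal E(\psi)=\sum_{b\to b'}\|\psi(b')-O_b\psi(b)\|^2 ,
$$
summed over the steps of all wires. If we transport the standard basis of $f_x$ along $\mathcal W_x$, then $\mathcal E$ splits on each wire into the forms of two free scalar paths. This change of basis acts within orbitals, so it does not affect the norms $\|\chi_x\cdot\chi_y\|$.

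\subsection{Chains with two resonant wells}

A {\em chain} is an operator in $\ell^2(\ZZ)$ with form $\sum_k|A_k\psi(k+1)-B_k\psi(k)|^2$, where $C_0^{-1}\le A_k,B_k\le C_0$. Real coefficients of either sign reduce to this case by changing the signs of basis vectors. Let $\varphi>0$ solve $A_k\varphi(k+1)=B_k\varphi(k)$. When a chain is part of a finite model, each of its basis vectors is understood to sit at one site.

\begin{proposition}\label{p41}
Let $K\ge0$ be a finite model. Suppose that, conditionally on an event of positive probability, $K$ has a direct summand which is a chain, with non-random $C_0$. Suppose further that this chain has increasing marked vertices $(k_i)_{i\in\ZZ}$, where $k_0$ sits at the origin, $k_i$ sits at distance at least $|i|$ from it, and $\varphi(k_0)=1$, such that the following holds.
\begin{itemize}
\item[{\rm (i)}] The increments of $W_i=\log_2\varphi(k_i)$ are i.i.d., symmetric and not almost surely zero. They take finitely many values, or they are integers with an exponential tail.
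\item[{\rm (ii)}] With probability at least $1-Ce^{-cn}$ we have, for all $|i|\le2n^2$, that $k_{i+1}-k_i\le n^4$ and
$$
2^{-n}\varphi(k_i)\le\varphi\le\max\{\varphi(k_i),\varphi(k_{i+1})\}\quad\mbox{on }[k_i,k_{i+1}].
$$
\end{itemize}
Then {\rm (SDL)} fails on $[0,E_1]$ for every $E_1>0$.
\end{proposition}

\begin{proof}[{\bf Proof.}]
{\bf Step 1.} For large $n$, the following event has probability at least $n^{-C}$:
$$
W_{2n}=0,\quad W\ge-n\mbox{ on }[0,2n],\quad W\le0\mbox{ on }[-n^2,2n+n^2],\quad W_{-n^2},W_{2n+n^2}\le-4n .
$$
The three stretches of the walk are independent, so we treat them separately. With probability at least $1/2$, $W_n$ lies in a set of polynomially many values. By symmetry, $\PP\{W_{2n}=0\}=\sum_w\PP\{W_n=w\}^2\ge n^{-C}$. A finite sequence with non-positive sum has a cyclic shift all of whose partial sums are non-positive. Requiring $W\le0$ on $[0,2n]$ therefore costs at most a factor $2n$. The probability of going below $-n$ there is exponentially small.

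On an outer stretch, the same cyclic argument shows that the walk stays non-positive with probability at least $1/(2n^2)$. By the central limit theorem, it ends below $-4n$ with probability at least $c$. Both events are decreasing in the increments, so they are positively correlated by Harris' inequality.

\smallskip
{\bf Step 2.} Assume this event and the one in (ii). Put $\epsilon=2^{-2n}$, $\lambda=\epsilon^4$ and $J=[k_{-n^2},k_{2n+n^2}]$. Then $|J|\le Cn^6$, $\varphi\le1$ on $J$, and $\varphi\le\epsilon^2$ at both ends of $J$. Moreover, $\varphi\ge\epsilon$ on $[k_0,k_{2n}]$ and $\varphi(k_{2n})=1$.

Let $f=\varphi 1_J$ and $g=(K+\lambda)^{-1}\delta_{k_0}$. Only the two bonds leaving $J$ contribute to $\langle f,Kf\rangle$. Hence
$$
1=\langle f,(K+\lambda)g\rangle^2\le\langle f,(K+\lambda)f\rangle\,g(k_0)\le C\lambda|J|\,g(k_0).
$$
With $u=g/\varphi$ we have
$$
\sum_kB_k^2\varphi(k)^2|u(k+1)-u(k)|^2=\langle g,Kg\rangle\le g(k_0).
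$$
By the Cauchy--Schwarz inequality,
$$
|g(k_{2n})-g(k_0)|^2\le C|J|\epsilon^{-2}g(k_0)\le C|J|^2\epsilon^2g(k_0)^2\le\tfrac14g(k_0)^2
$$
for large $n$. Thus $\lambda g(k_{2n})\ge cn^{-6}$.

\smallskip
{\bf Step 3.} Let $I=[0,E_1]$. Inserting $P_I(K)$ changes $\lambda(K+\lambda)^{-1}$ by at most $\lambda/E_1$, which is exponentially small in $n$. For $E\ge0$ we have
$$
\frac\lambda{E+\lambda}=\int_0^\infty\lambda e^{-\lambda s}e^{-sE}\,ds=\int e^{-itE}\,d\nu(t),
$$
where $\nu$ is a mixture of Cauchy distributions. Therefore, with probability at least $n^{-C}$,
$$
\sup_t\||X|^pe^{-itK}P_I(K)\chi_0\|\ge cn^{p-6}.
$$
As $n$ is arbitrary, the expectation is infinite for $p>C+6$.
\end{proof}

\subsection{An uncomputable phase diagram}

In Theorem \ref{t31} the number $N$ grows with the machine. Undecidability of (SDL) does not depend on this. Let $M_1,M_2,\dots$ be an effective list of all Turing machines, run on the empty input.

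\begin{theorem}\label{t42}
There are $N$ and a family $H_\theta=T(\theta)+V_\omega\ge0$ in $\ell^2(\ZZ^2;\CC^N)$ with the following properties. The entries of $T(\theta)$ are trigonometric polynomials in $\theta/2$. The i.i.d.\ potential takes finitely many values and does not depend on $\theta$. For $\theta=2^{-j-2}\pi$, $j\ge1$, the operator $H_\theta$ is a finite model, and:
\begin{itemize}
\item[{\rm (a)}] If $M_j$ halts, then $\EE\{Q(x,y)\}\le Ce^{-c|x-y|}$.
\item[{\rm (b)}] If $M_j$ does not halt, then {\rm (SDL)} fails on $[0,E_1]$ for every $E_1>0$.
\end{itemize}
\end{theorem}

\begin{proof}[{\bf Proof.}]
Let $M$ be the following machine. On input $0$ it halts with its head on cell $1$. On input $i\ge1$ it simulates $M_i$. If the simulation ends, it moves its head to cell $2^i$ and halts. By (HALT), the values of $n_x$ at accepting sites are $1$ and those $2^i$ for which $M_i$ halts. Choose $\vartheta(\Stop)=\pi/4$, $\vartheta(\Cnt)=\theta$, and $\vartheta(s)=0$ otherwise. Then
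$$
\Theta_x=\frac\pi4+n_x\theta .
$$
Add one orbital $\In_x$ per site. Let $\Pi_x$ be the identity or the exchange of the two components, according to an independent fair coin at $x$. Define $H_\theta$ by the form
$$
\mathcal E(\psi)+\sum_x\Big(\|\psi(f_x)-\Pi_x\psi(\In_x)\|^2+|\psi_1(l_x)|^2+|\psi_1(\In_{x+e_1})-\psi_2(\In_x)|^2\Big),
$$
where subscripts denote components. If $u_1,u_2$ are the coordinates of $\psi(l_x)$ in the transported basis, then
$$
|\psi_1(l_x)|^2=|u_1\cos\Theta_x-u_2\sin\Theta_x|^2 .
$$
This bond joins the far ends of the two scalar paths in $\mathcal W_x$. Each row is thus a single scalar path, which runs out and back along every wire. All its other bonds have coefficients $1$.

Let $\theta=2^{-j-2}\pi$. If $n_x=2^i$, then $\Theta_x=\frac\pi4(1+2^{i-j})$, which lies in $\frac\pi2\ZZ$ exactly if $i=j$.

If $M_j$ halts, the sites with $n_x=2^j$ have $\cos\Theta_x=0$ and cut the path. By (HALT) and Proposition \ref{p23}(iv), as in Step 6 of Section 3, one piece meets both $x$ and $y$ with probability at most $Ce^{-c|x-y|}$. Otherwise $Q(x,y)=0$. This proves (a).

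If $M_j$ does not halt, $\Theta_x$ takes finitely many values modulo $2\pi$, none of them in $\frac\pi2\ZZ$. So each row is a chain. In the cell of $x$, the function $\varphi$ changes exactly once, by the factor $|\cot\Theta_x|$ or $|\tan\Theta_x|$, according to the coin. This factor is $1$ at non-accepting sites, and differs from $1$ if $n_x=1$. Condition on $0$ being accepting, and let $k_i$ be the second component of $\In_{x_i}$. Then (REN) gives hypothesis (i) of Proposition \ref{p41}. Hypothesis (ii) follows from the exponential tail of the gaps and Proposition \ref{p23}(iv). This proves (b).
\end{proof}

\subsection{Multi-scale analysis without a Wegner estimate}

So far halting has produced localization. We now make it destroy localization. Let $K_\Lambda$ denote the compression of $K$ to $\ell^2(\Lambda;\CC^N)$.

\begin{theorem}\label{t43}
There is an algorithm that assigns to each Turing machine $M$ a finite model $K=K^M$, with $\inf\sigma(K)=0$ almost surely, such that the following holds.
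\begin{itemize}
\item[{\rm (a)}] If $M$ does not halt, then $\EE\{Q(x,y)\}\le C\exp(-c|x-y|^{1/20})$, so that {\rm (SDL)} holds on $\RR$. Moreover, for all large $L$,
\begin{equation}\label{initial}
\PP\{\inf\sigma(K_{\Lambda_L(0)})>L^{-1/4}\}\ge1-\exp(-cL^{1/20}).
\end{equation}
\item[{\rm (b)}] If $M$ halts, then {\rm (SDL)} fails on $[0,E_1]$ for every $E_1>0$.
\end{itemize}
\end{theorem}

\begin{proof}[{\bf Proof.}]
{\bf Step 1.} {\it The operator.} Let $\vartheta(\Acc)=\pi/2$ and $\vartheta(s)=0$ otherwise. Add orbitals $\Mid_x,\Out_x$, and define $K$ by the form
\begin{align*}
\mathcal E(\psi)+\sum_x\Big(&(1+\xi_x)\|\psi(\Mid_x)-\diag(2,\tfrac12)\psi(l_x)\|^2\\
&+(1+\xi'_x)\|\psi(\Out_x)-\psi(\Mid_x)\|^2+\|\psi(f_{x+e_1})-\psi(\Out_x)\|^2\Big).
\end{align*}
Each row splits into two chains. The function $\varphi$ doubles in a cell that the chain leaves in the first component, and halves otherwise. At accepting sites the two chains exchange components. Arbitrarily long wires occur, so $0\in\sigma(K)$. Let $\kappa_0$ be a non-random bound for $\|K\|$.

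\smallskip
{\bf Step 2.} {\it Proof of {\rm (b)}.} Condition on $0$ being accepting, and take the chain that leaves the cell of $0$ in the second component. Let $k_i$ be its vertex in the orbital $f_{x_{2i}}$. From $k_i$ to $k_{i+1}$, the function $\varphi$ is first halved $G_{2i}$ times and then doubled $G_{2i+1}$ times. Hence $W_{i+1}-W_i=G_{2i+1}-G_{2i}$. By (REN) and Proposition \ref{p23}(iv), Proposition \ref{p41} applies.

\smallskip
{\bf Step 3.} {\it Low energies.} From now on $M$ does not halt. Each chain then has the form
$$
\sum_k\rho_k^{-1}|\psi(k+1)-b_k\psi(k)|^2 .
$$
In every cell, two consecutive bonds have independent random $\rho_k\in[\frac12,1]$ with a common bounded density $\mathsf p$. We call these the random bonds. On the first of the two, $b_k=2$ throughout one chain and $b_k=\frac12$ throughout the other. All other $\rho_k$ and $b_k$ equal $1$.

Let $\psi$ be supported in finitely many cells with at most $\ell$ orbitals each. On a maximal stretch of consecutive such cells we can recover $\psi$ from the numbers $\psi(k+1)-b_k\psi(k)$. We solve from the right if $b_k\ge1$, and from the left if $b_k\le1$. The kernel of this inverse is at most $C2^{-|k-k'|/\ell}$. By Young's inequality,
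\begin{equation}\label{hardy}
\langle\psi,K\psi\rangle\ge c_0\ell^{-2}\|\psi\|^2 .
\end{equation}
Taking $\ell=L^{1/10}$ gives \eqref{initial}.

Now let $r=|x-y|$ be large, $\ell=r^{1/10}$ and $E_*=c_0\ell^{-2}/2$. Except with probability $C\exp(-cr^{1/20})$, all cells that meet $\Lambda=\Lambda_r(x)$ have at most $\ell$ orbitals. We fix letters with this property. Since $K$ has range $1$, we have $(1-K/\kappa_0)^r\chi_x=(1-K_\Lambda/\kappa_0)^r\chi_x$. So \eqref{hardy} yields
\begin{equation}\label{low}
\|P_{[0,E_*]}(K)\chi_x\|\le\Big(\frac{1-2E_*/\kappa_0}{1-E_*/\kappa_0}\Big)^r\le\exp(-cr^{4/5}).
\end{equation}

\smallskip
{\bf Step 4.} {\it A contraction.} Let $\mathcal C$ be convolution with $\mathsf p$ in $L^2(\RR)$. For a real M\"obius map $g$, let $\mathcal U_gh=|g'|^{1/2}\,h\circ g$, which is unitary.

\smallskip
{\bf Claim.} If $g(t)=t/(1+Et)$ and $0<E\le\kappa_0$, then $\|\mathcal C\,\mathcal U_g\,\mathcal C\|\le1-cE^2$.

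\smallskip
{\it Proof.} Let $\|h\|=1$, $h_1=\mathcal Ch$ and $h_2=\mathcal U_gh_1$. Suppose that $\|\mathcal Ch_2\|^2=1-\epsilon\ge\frac12$. Then $\mathcal C$ lowers the squared norms of $h$ and of $h_2$ by at most $\epsilon$. Since $1-|\hat{\mathsf p}(\tau)|^2\ge c|e^{i\tau}-1|^2$, translation by $1$ changes $h$ and $h_2$ by at most $C\sqrt\epsilon$ in norm. The same then holds for $h_1$. From
$$
\int_a^{a+1}|f|^2=\int_{-\infty}^a\big(|f(t+1)|^2-|f(t)|^2\big)\,dt
$$
we see that $|h_1|^2$ and $|h_2|^2$ have integral at most $C\sqrt\epsilon$ over every unit interval. Now $g$ maps the complement of $[-2/E,0]$ into $[0,2/E]$. Hence
$$
\tfrac12\le\|h_2\|^2\le\int_{-2/E}^0|h_2|^2+\int_0^{2/E}|h_1|^2\le C(1+E^{-1})\sqrt\epsilon ,
$$
and so $\epsilon\ge cE^2$.

\smallskip
{\bf Step 5.} {\it High energies.} Compress a chain to a long finite interval. For a normalized eigenfunction $\psi$ with eigenvalue $E$, put $J_k=\rho_k^{-1}(\psi(k+1)-b_k\psi(k))$. The eigenvalue equation reads
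\begin{equation}\label{current}
J_{k-1}-b_kJ_k=E\psi(k).
\end{equation}

{\bf Claim.} If $n<m$ are random bonds with $\nu$ complete cells between them, then the average over the $\rho$'s satisfies
\begin{equation}\label{high}
\EE_\rho\Big\{\sum_{\psi:\,E>E_*}|J_n||J_m|\Big\}\le C\exp(-cE_*^2\nu).
\end{equation}

{\it Proof.} For given $E$, take the solution that satisfies the right boundary condition and put $y_k=\psi(k+1)/J_k$. This number depends only on the $\rho_{k'}$ with $k'>k$. By \eqref{current},
$$
y_{k-1}=g_k(y_k-\rho_k),\qquad\Big|\frac{J_k}{J_{k-1}}\Big|=|g_k'(y_k-\rho_k)|^{1/2},\qquad g_k(t)=\frac t{b_k^2+Et}.
$$
Let $F(E)=|J_m/J_n|$ for this solution. Let $w=b_n\psi(n)/J_n$ for the solution that satisfies the left boundary condition; it depends only on the $\rho_{k'}$ with $k'<n$. At an eigenvalue with $J_n\ne0$ we have $y_n-w=\rho_n$. Thus $h(y_n)=1$, where $h$ is the indicator function of $w+[\frac12,1]$.

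Let $\mu$ be the spectral measure of the vector $\delta_{n+1}-b_n\delta_n$. The sum in \eqref{high} is at most $4\int_{E>E_*}F\,h(y_n)\,d\mu$, and this integrand does not depend on $\rho_n$. The variable $\rho_n^{-1}$ is uniform on $[1,2]$, and it is the coupling constant of the rank one perturbation along that vector. By spectral averaging, the mean of $\mu$ over $\rho_n$ is at most Lebesgue measure. It remains to bound $\EE_\rho\{F\,h(y_n)\}$ for almost every $E\in(E_*,\kappa_0]$.

Condition on $w$ and $y_m$, and put $(\mathcal C_kf)(t)=\EE\{f(t-\rho_k)\}$. The conditional expectation equals
$$
\int\mathsf p(\rho)\,\big(\mathcal U_{g_m}\mathcal C_{m-1}\mathcal U_{g_{m-1}}\cdots\mathcal C_{n+1}\mathcal U_{g_{n+1}}h\big)(y_m-\rho)\,d\rho .
$$
All operators here are contractions in $L^2(\RR)$, and $\|h\|\le1$. Each of the $\nu$ cells supplies a factor $\mathcal C\,\mathcal U_g\,\mathcal C$ as in Step 4. The integral is therefore at most $\|\mathsf p\|_2(1-cE_*^2)^\nu$, which proves the claim.

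\smallskip
{\bf Step 6.} {\it Proof of {\rm (a)}.} Let $n,n+1$ be the random bonds of a cell with at most $\ell$ orbitals. For $E>E_*$, \eqref{current} gives $|\psi(n+1)|\le(|J_n|+|J_{n+1}|)/E_*$. Since the transfer matrices are bounded,
$$
|\psi|\le e^{C\ell}(|J_n|+|J_{n+1}|)\quad\mbox{on the whole cell}.
$$
If a cell meeting $x$ and a cell meeting $y$ belong to the same row, at least $r/2$ cells lie between them. We apply \eqref{high}, remove the truncation, and add \eqref{low}. This gives
$$
\EE_\rho\{Q(x,y)\}\le\exp(-cr^{4/5})+C\exp(Cr^{1/10}-cr^{3/5})
$$
for the letters fixed in Step 3. The remaining letters have probability at most $C\exp(-cr^{1/20})$.
\end{proof}

By the Combes--Thomas estimate, \eqref{initial} is an initial length scale estimate at the bottom of the spectrum, of the kind that starts the analysis in \cite{ds}. There it is needed at one scale beyond a threshold $\overline L$ that depends on the Wegner estimate. Without such an estimate, no effective threshold exists, even if it may depend on all coefficients of the model.

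\begin{corollary}\label{c44}
\begin{itemize}
\item[{\rm (i)}] Neither the finite models that satisfy {\rm (SDL)} on $\RR$, nor those that do not, form a recursively enumerable set. Thus no condition that can be verified by a terminating computation is both necessary and sufficient for {\rm (SDL)}, or for its failure.
\item[{\rm (ii)}] Let $q$ be a positive integer. There is no computable function $\overline L$ such that, for every finite model $K\ge0$, the validity of
$$
\PP\{\inf\sigma(K_{\Lambda_L(0)})>L^{-1/4}\}>1-L^{-q}
$$
for some $L\ge\overline L(K)$ implies {\rm (SDL)} on some interval $[0,E_1]$, $E_1>0$.
\end{itemize}
\end{corollary}

\begin{proof}[{\bf Proof.}]
By Theorems \ref{t43} and \ref{t31}, an enumeration of either set in (i) would enumerate the non-halting machines. In (ii), the event is given by a strict inequality for a computable continuous function of finitely many variables. Its probability can therefore be approximated effectively from below. Given $\overline L$, we could search for an $L\ge\overline L(K^M)$ at which the hypothesis holds. By \eqref{initial} the search succeeds if $M$ does not halt. By Theorem \ref{t43}(b) it cannot succeed if $M$ halts. This would again enumerate the non-halting machines.
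\end{proof}

\end{document}
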